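\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[subsection]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{remark}[Def]{Remark}
\newtheorem{Th1}{Theorem}

\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\C}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\sM}{\mathsf M}
\newcommand{\sH}{\mathsf H}
\newcommand{\sG}{\mathsf G}
\newcommand{\sF}{\mathsf F}
\newcommand{\GK}{\mathsf{GK}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{On the Hodge structures in the cohomology of $\M_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cohomology of the moduli stacks $\M_g$, with constant coefficients and no marked points, generates the same Tannakian category of pure Hodge structures as the cohomology of all the stacks $\Mb_{h,n}$. More precisely, every simple Hodge structure in the cohomology of $\Mb_{h,n}$ which does not come from smaller genera occurs in the cohomology of $\M_g$ for all large $g$. It does so at a fixed distance from the virtual cohomological dimension, with exponentially growing multiplicity. This applies in particular to all level one Siegel cusp forms of degree two and cohomological weight. The proof attaches cycles of the Kontsevich graph complex to a curve of genus $h$ and needs no information about higher genera.
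\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Introduction}
A. Kalugin \cite{Kal} proved a conjecture of A. C\u{a}ld\u{a}raru, according to which the Merkulov--Willwacher ribbon graph complex computes, in genus at least two, the compactly supported cohomology of the moduli stacks of unmarked curves:
\begin{equation}\label{cald}
H^{i}\big(\mathsf{RGC}_1(\delta+\Delta_1)\big)_{g\geq 2}\cong\prod_{g\geq 2}H_c^{2g+i-1}(\M_g,\Q).
\end{equation}
The right hand side carries mixed Hodge structures. In this paper we ask which simple Hodge structures they contain.

The weight spectral sequence gives an upper bound: everything is built from the cohomology of the stacks $\Mb_{h,n}$. That cohomology is very rich. It contains the elliptic cusp forms of level one for $h=1$, the Siegel cusp forms of degree two for $h=2$ \cite{Pet}, and is largely unknown for $h\geq 3$. It is not clear how much of this is left when marked points and nodes are removed. For instance, $\M_2$ has the rational cohomology of a point.

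The known results treat one Hodge structure at a time. M. Chan, S. Galatius and S. Payne \cite{CGP} identified the weight zero part of $H_c^\bullet(\M_g)$ with the cohomology of the Kontsevich graph complex. S. Payne and T. Willwacher found the exterior square of graph cohomology in weight two \cite{PW2}, and its tenth symmetric power, tensored with the Hodge structure of the cusp form $\Delta$, in weight eleven \cite{PW11}. S. Canning, H. Larson, S. Payne and T. Willwacher continued this with the cusp form of weight sixteen and with holomorphic forms of small degree \cite{CLPW1,CLPW2}. These works start from a description of the relevant part of $H^k(\Mb_{g,n})$ for \emph{all} $g$ and $n$. Such descriptions are available only for small $k$.

\subsection{Main results}
We say that a simple rational Hodge structure $\sM$ \emph{occurs} in a mixed Hodge structure $H$ if a Tate twist of $\sM$ is a direct summand of $\gr^WH$. Our first result says that the upper bound above is attained.

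\begin{Th1}\label{thA}
Let $h\geq 1$. Every simple Hodge structure which occurs in $H^\bullet(\Mb_{h,n})$ occurs in $H^\bullet(\M_g)^{\otimes h}$ for all sufficiently large $g$. Consequently the two families
$$
\{\gr^WH^\bullet(\M_g)\}_{g\geq 2}\qquad\text{and}\qquad\{H^\bullet(\Mb_{h,n})\}_{2h+n-2>0}
$$
generate the same Tannakian category.
\end{Th1}

The tensor power is only needed for Hodge structures which already come from products. We call $\sM$ \emph{primitive of genus} $h\geq 1$ if it occurs in $H^\bullet(\Mb_{h,n})$ for some $n$, but does not occur in the cohomology of any product
\begin{equation}\label{prod}
\Mb_{h_1,n_1}\times\dots\times\Mb_{h_r,n_r},\qquad h_i<h,\quad h_1+\dots+h_r\leq h.
\end{equation}
Let $\beta_0=1.3247\ldots$ be the real root of $t^3-t-1$.

\begin{Th1}\label{thB}
Let $\sM$ be primitive. There are an integer $k$ and a Tate twist $\sM'$ of $\sM$ such that, for every $0<\beta<\beta_0$ and all sufficiently large $g$, the multiplicity of $\sM'$ in $\gr^WH_c^{2g+k}(\M_g)$ is greater than $\beta^g$.
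\end{Th1}

This follows from a more precise statement. Denote by $\sH^j_m$ the cohomology of the Kontsevich graph complex $\mathsf{GC}_2$ in degree $j$ and loop order $m\geq 2$, and put $\sH=\bigoplus\sH^j_m$. Schur functors $S_\lambda\sH$ are formed with the Koszul signs given by $j$. For a partition $\lambda$ with at most $h$ rows, $\mathbb V_\lambda$ is the irreducible symplectic local system of weight $|\lambda|$ on $\M_h$. We write $H_\sM$ for the sum of all summands of $\gr^WH$ which are Tate twists of $\sM$.

\begin{Th1}\label{thC}
Let $\sM$ be primitive of genus $h\geq 2$, and let $d$ be the least integer such that $\sM$ occurs in $H^d(\M_h,\mathbb V_\lambda)$ for some $\lambda$. For all $j$, all $m\geq 1$ and all $\lambda\neq\emptyset$ there are embeddings of Hodge structures
\begin{align*}
H^d(\M_h,\mathbb V_\lambda)_\sM\otimes(S_\lambda\sH)^j_m&\hookrightarrow\gr^WH_c^{2m+j+d+2|\lambda|}(\M_{h+m}),\\
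H^d(\M_h,\Q(-1))_\sM\otimes(\Lambda^2\sH)^j_m&\hookrightarrow\gr^WH_c^{2m+j+d+4}(\M_{h+m}).
\end{align*}
\end{Th1}

The version for $h=1$ is Proposition \ref{genusone}. In genus two the hypothesis is easy to check. Recall that the inner cohomology $H^3_!(\mathcal A_2,\mathbb V_{a,b})$ is pure of weight $a+b+3$ and contains the level one Siegel cusp forms of weight $\Sym^{a-b}\otimes\det^{b+3}$ \cite{FC,Pet}.

\begin{Th1}\label{thD}
Let $a\geq b\geq 0$. Every simple summand of $H^3_!(\mathcal A_2,\mathbb V_{a,b})$ occurs in $H^\bullet(\M_g)$ for all sufficiently large $g$. If it does not occur in any $H^\bullet(\Mb_{1,n})$, then it is a summand of
$$
\gr^WH_c^{8a+12b+3}(\M_{3a+5b+2}).
$$
\end{Th1}

For example, the form of weight $\Sym^6\otimes\det^8$ contributes to $H_c^{151}(\M_{60})$.

We do not prove that the tensor power in Theorem \ref{thA} can be removed. That would require attaching several curves of positive genus to one graph, which our construction does not do.

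\subsection{Techniques}
The weight graded pieces of $H^\bullet_c(\M_g)$ are dual to the homology of a complex of stable graphs $\Gamma$ decorated by classes in $H_\bullet(\Mb_\Gamma)$, whose differential contracts edges. We use graphs with one vertex of genus $h$, the \emph{root}, and all other vertices of genus zero. If $\sM$ is primitive, these graphs form a quotient complex of the $\sM$-part. The difficulty is to lift cycles from this quotient. Contracting a loop at the root produces a class on $\Mb_{h+1,n}$, about which nothing is known. We avoid this by constructing cycles which contain \emph{no loops}. There are three steps.

\begin{enumerate}[(a)]
\item In the lowest degree $d$ in which $\sM$ occurs, the Leray spectral sequence over $\M_h$ has an edge map. It carries relations valid for a single curve $C$ to exact relations on $\Mb_{h,n}$ (Lemma \ref{edge}).
\item An explicit formula attaches any cycle of the Kontsevich graph complex to $C$ along a simple closed curve, without creating loops (Lemma \ref{Phi} and Proposition \ref{key}).
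\item Cutting bridges defines a chain map which recovers the attached cycles (Lemma \ref{cut}). Hence the resulting classes are not zero.
\end{enumerate}

The idea of attaching graph classes to a distinguished vertex, and the shape of the answer in Theorem \ref{thC}, come from \cite{PW2,PW11}. Graph complexes with a vertex decorated by a functor on finite sets appear in \cite{CLPW1,CLPW2}. That graph cohomology splits off the complex of graphs with one leg is due to V. Turchin and T. Willwacher \cite{TW}. What we add are the loopless representatives and step (a). Together they remove the need to know the cohomology of $\Mb_{g,n}$.

\subsection{Relation to ribbon graphs}
By \eqref{cald} and Theorem \ref{thB}, each primitive Hodge structure occurs with infinite multiplicity in a single cohomology group of $\mathsf{RGC}_1(\delta+\Delta_1)$, namely the one of degree $k+1$. For the trivial Hodge structure this is the embedding of the Grothendieck--Teichm\"uller Lie algebra obtained in \cite{CGP,Kal}. Thus the same phenomenon takes place for a set of generators of the whole Tannakian category of Theorem \ref{thA}.

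\subsection{Structure of the paper}
In Section 1 we recall the weight spectral sequence and draw two consequences of primitivity. Section 2 is combinatorial and contains the operations of cutting bridges and of attaching a root. In Section 3 we construct loopless cycles over a fixed curve. The theorems are proved in Section 4.

\section{Preliminaries}

\subsection{Notation}
Homology and cohomology have rational coefficients. Mixed Hodge structures are graded polarisable, so pure Hodge structures form a semisimple category. The functor $H\mapsto H_\sM$ is exact. It commutes with duality, because the dual of $\sM$ is a Tate twist of $\sM$.

We put $[n]=\{1,\dots,n\}$ and write $\det S=\bigwedge^{|S|}\Q^S$ for a finite set $S$. A graph $\Gamma$ has a set of edges $E(\Gamma)$, and each edge consists of two \emph{flags}. The valence of a vertex $v$ is denoted by $|v|$. A \emph{loop} is an edge whose two flags lie at the same vertex, and the \emph{loop order} is the first Betti number. An \emph{orientation} is a generator $o$ of $\det E(\Gamma)$. For an edge $e$ we define $\iota_eo$ by $o=e\wedge\iota_eo$. A graph is \emph{simple} if it has neither loops nor multiple edges.

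A \emph{rooted graph} is a connected graph with a distinguished vertex, the root, such that all other vertices have valence at least three. The other vertices are called \emph{ordinary}. The set of flags at the root is denoted by $S_\Gamma$.

\subsection{The Getzler--Kapranov complex}
For a stable graph $\Gamma$ let $\Mb_\Gamma$ be the product of the moduli stacks of stable curves attached to its vertices. For $g\geq2$ put
$$
\GK_g=\bigoplus_{\Gamma}\big(\det E(\Gamma)\otimes H_\bullet(\Mb_\Gamma)\big)_{\Aut\Gamma},\qquad
\partial(\Gamma,o,a)=\sum_{e\in E(\Gamma)}(\Gamma/e,\iota_eo,\xi_{e*}a).
$$
Here $\Gamma$ runs over stable graphs of genus $g$ without legs, and $\xi_e\colon\Mb_\Gamma\to\Mb_{\Gamma/e}$ is the gluing map. This complex is dual to the first page of the weight spectral sequence, which degenerates at the second page \cite{Del2}; see \cite{GK,PW2}. We will use this in the following form:

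\begin{Prop}\label{wss}
The homology of $\GK_g$ at graphs with $r$ edges and decorations in $H_q$ is dual, as a Hodge structure, to $\gr^W_qH_c^{q+r}(\M_g)$.
\end{Prop}

Until Subsection \ref{last} we fix a primitive Hodge structure $\sM$ of genus $h$. We regard a rooted graph of loop order $m\geq 1$ as a stable graph of genus $g=h+m$, by giving genus $h$ to the root and genus zero to the ordinary vertices. Let $\M^{rt}_{h,S}\subset\Mb_{h,S}$ be the open substack of curves with rational tails.

\begin{Lemma}\label{prim}
We have the following:
\begin{enumerate}[(i)]
\item The stable graphs which are not rooted graphs span a subcomplex of $(\GK_g)_\sM$. Denote the quotient by $\mathsf R$.
\item A cycle of $\mathsf R$ which is supported on graphs without loops is also a cycle of $(\GK_g)_\sM$.
\item The maps $H_c^\bullet(\M^{rt}_{h,S})_\sM\to H^\bullet(\Mb_{h,S})_\sM\to H^\bullet(\M^{rt}_{h,S})_\sM$ are isomorphisms.
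\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that $\Gamma/e$ is a rooted graph and $\Gamma$ is not. Then $e$ is either a loop at a vertex of genus $h-1$, or it joins two vertices of positive genera with sum $h$. In both cases $\Mb_\Gamma$ has the form \eqref{prod}, so $H_\bullet(\Mb_\Gamma)_\sM=0$. This gives (i). Contracting an edge of a rooted graph which is not a loop gives a rooted graph, which proves (ii).

The complement of $\M^{rt}_{h,S}$ is a union of boundary strata. These strata, and all strata in their closures, are finite quotients of open parts of products \eqref{prod}. So $\sM$ does not occur in the cohomology of the complement, and the first map in (iii) is an isomorphism. The second map is its Poincar\'e dual.
\end{proof}

\subsection{The edge map}
Let $B=\M_h$ if $h\geq2$ and $B=\M_{1,1}$ if $h=1$. Let $\C\to B$ be the universal curve, $C$ a fibre, and $V=H_1(C)$. We identify local systems on $B$ with their fibres at $C$, and write $V_\lambda\subset S_\lambda V$ for the dual of $\mathbb V_\lambda$.

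Call a variation of Hodge structure on $B$ \emph{symplectic} if it is a direct sum of Tate twists of the $V_\lambda$. The monodromy is Zariski dense in $\mathrm{Sp}(V)$, so the $V_\lambda$ are absolutely irreducible and pairwise distinct as local systems. Consider symplectic variations of one fixed weight. Then every morphism of local systems between them is a morphism of variations, and every local subsystem is a symplectic direct summand.

Let $C[S]\to C^S$ be the Fulton--MacPherson space \cite{FM}. It is obtained from $C^S$ by blowing up the diagonals $\Delta_T$ with $|T|\geq3$, in order of increasing dimension. Let $\C[S]\to\C^S$ be the relative version over $B$. By the blow-up formula the variations $H_q(C[S])$ are symplectic. For $h\geq2$ we have $\M^{rt}_{h,S}=\C[S]$. For $h=1$ and $S\neq\emptyset$, the stack $\M^{rt}_{1,S}$ is the quotient of $\C[S]$ by translations, and the homology of its fibres is symplectic as well.

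By Lemma \ref{prim}(iii) and the Leray spectral sequence, $\sM$ occurs in some $H^p(B,\mathbb V_\lambda)$. Let $d$ be the least such $p$. For a symplectic variation $W$ put
$$
\cH(W):=H_d(B,W)_\sM .
$$
This is an additive functor on a semisimple category, so it is exact.

\begin{Lemma}\label{edge}
Let $\mathcal X\to B$ be smooth and projective, with fibre $X$, and suppose that all variations $H_q(X)$ are symplectic. Then there are injections
$$
\varepsilon\colon\cH(H_q(X))\longrightarrow H_{d+q}(\mathcal X)_\sM,
$$
which commute with the pushforward along any morphism of such families over $B$.
\end{Lemma}

\begin{proof}
The Leray spectral sequence is a spectral sequence of mixed Hodge structures \cite{Ara,Sai}, and it degenerates at the second page \cite{Del1}. So $H_i(\mathcal X)_\sM$ has a natural increasing filtration whose $p$-th graded piece is $H_p(B,H_{i-p}(X))_\sM$. These pieces vanish for $p<d$. Hence the piece with $p=d$ is a subobject.
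\end{proof}

\section{Graph complexes}

\subsection{The Kontsevich graph complex}
Let $\sG$ be the space spanned by oriented connected graphs whose vertices have valence at least three. We divide by isomorphisms, by the relation $(\Gamma,-o)=-(\Gamma,o)$, and by graphs with a loop. The differential is $\partial(\Gamma,o)=\sum_e(\Gamma/e,\iota_eo)$. A graph with a multiple edge has an automorphism reversing its orientation, so $\sG$ is spanned by simple graphs.

Write $\sH_\bullet$ for the homology of $\sG$. Its part of loop order $m$ with $2m+j$ edges is dual to $\sH^j_m$. By T. Willwacher \cite{Wil} and F. Brown \cite{Br}, $\sH^0$ contains a free Lie algebra with one generator $\sigma_m\in\sH^0_m$ for each odd $m\geq3$. As explained in \cite{CGP}, this gives
\begin{equation}\label{growth}
\dim\sH^0_m>\beta^m\qquad\text{for }0<\beta<\beta_0\text{ and all sufficiently large }m.
\end{equation}
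By the recent proof of the Deligne--Drinfeld conjecture (see \cite{Wil2}) this free Lie algebra is all of $\sH^0$, but we will not need this.

\subsection{Cutting bridges}
Let $N$ be a contravariant functor from finite sets to vector spaces or Hodge structures. Put
$$
\sG(N)=\bigoplus_{\Gamma\text{ rooted}}\big(\det E(\Gamma)\otimes N(S_\Gamma)\big)_{\Aut\Gamma}.
$$
The differential contracts the edges which are not loops. Suppose that $e$ has a flag $s$ at the root, and let $T$ be the set of remaining flags at its other end. Then $S_{\Gamma/e}=(S_\Gamma\setminus s)\sqcup T$, and we apply $N$ to the map $S_{\Gamma/e}\to S_\Gamma$ which sends $T$ to $s$.

Graphs in which the root lies on a circuit span a subcomplex; here a loop counts as a circuit. Let $\sG^{br}(N)$ be the quotient. It is spanned by the graphs in which every edge at the root is a bridge. Put $N^+(S)=N(S\sqcup\{+\})$, and define
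$$
P\colon\sG^{br}(N)\longrightarrow\sG^{br}(N^+)\otimes\sG
$$
as a sum over all bridges $e$ of $\Gamma$. Deleting $e$ leaves a component $\Gamma'$ containing the root and a second component $\Gamma''$. Write $o=e\wedge o'\wedge o''$ accordingly. Let $\varphi\colon S_{\Gamma'}\sqcup\{+\}\to S_\Gamma$ be the map which is the inclusion on $S_{\Gamma'}$ and sends $+$ to the flag at the root leading towards $\Gamma''$. The contribution of $e$ to $P(\Gamma,o,a)$ is
$$
(\Gamma',o',N(\varphi)a)\otimes(\Gamma'',o'').
$$
It is declared to be zero if deleting $e$ leaves an ordinary vertex of valence two.

\begin{Lemma}\label{cut}
We have $P\partial+\partial P=0$.
\end{Lemma}

\begin{proof}
Both compositions are sums over pairs consisting of a bridge $e$ and an edge $e_1\neq e$ which is not a loop. Deleting $e$ and contracting $e_1$ in either order give the same graphs and decorations, with opposite orientations. Moreover, deleting a bridge destroys no circuit. So the root lies on a circuit in one order exactly when it does in the other.

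Hence the two terms cancel, except possibly when deleting $e$ leaves an ordinary vertex $v$ of valence two, which the contraction of $e_1$ removes. Such a term appears only in $P\partial$. Let $e_2$ be the third edge at $v$. The pairs $(e,e_1)$ and $(e,e_2)$ give the same graphs with opposite orientations. They also give the same decoration. Indeed, if $e_1$ has a flag $s$ at the root, then in both cases $+$ and the root flag of the surviving edge are sent to $s$. So these terms cancel in pairs.
\end{proof}

Now project $\sG(N)$ to $\sG^{br}(N)$ and apply $P$ to the first tensor factor $n$ times. Then project that factor to loop order zero, where the only graph is the root without edges. We obtain a map
\begin{equation}\label{Pi}
\Pi_n\colon\sG(N)\longrightarrow N([n])\otimes\sG^{\otimes n},
\end{equation}
which commutes with the differentials up to the sign $(-1)^n$ and is natural in $N$.

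\subsection{Attaching a root}
A \emph{marking} of a rooted graph is an injection $\mu\colon[n]\to S_\Gamma$. Let $\mathsf B_n$ be the complex spanned by oriented rooted graphs with a marking. Its differential contracts the edges which are not loops. If the contracted edge contains the flag $\mu(i)$, we sum over all ways of moving the mark $i$ to one of the remaining flags at the other end of that edge. All other marks stay in place. Gluing $n$ graphs at their roots and multiplying their orientations defines a chain map
\begin{equation}\label{wedge}
\mathsf B_1^{\otimes n}\longrightarrow\mathsf B_n.
\end{equation}

Let $(\Gamma,o)$ be a generator of $\sG$ without loops. We define three kinds of elements of $\mathsf B_1$.
\begin{enumerate}[(a)]
\item For a vertex $v$, the graph $\Gamma_v$ is obtained by joining $v$ to a new root by an edge $b$. The flag at the root is marked, and the orientation is $b\wedge o$.
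\item Let $f$ be a flag at $v$, belonging to an edge $e$ from $v$ to $w$. The graph $\Gamma_f$ is obtained by subdividing $e$ by a new root into an edge $e'$ containing $v$ and an edge $e''$ containing $w$. The root flag of $e''$ is marked. The orientation is $e'\wedge o$, where $e''$ takes the place of $e$ in $o$.
\item For a flag $f$ at $v$, the graph $\Gamma^f$ is $(\Gamma,o)$ with root $v$ and marked flag $f$.
\end{enumerate}

\begin{Lemma}\label{Phi}
The formula
$$
\Phi(\Gamma)=\sum_v(|v|-2)\,\Gamma_v+\sum_f\Gamma_f
$$
defines a map $\Phi\colon\sG\to\mathsf B_1$ with $\partial\Phi+\Phi\partial=0$. It preserves the loop order, adds one edge, and takes values in the span of simple graphs.
\end{Lemma}

\begin{proof}
The formula is invariant under isomorphisms and linear in $o$, so $\Phi$ is well defined. In particular it vanishes on graphs with a multiple edge. If $\Gamma$ is simple, so are $\Gamma_v$ and $\Gamma_f$.

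We first contract the edges at the root. Contracting $b$ in $\Gamma_v$ gives the sum of the $\Gamma^f$ over the flags $f$ at $v$. In $\Gamma_f$, contracting $e'$ gives $\Gamma^f$. Contracting $e''$ gives $-\sum\Gamma^{f'}$, where $f'$ runs over the flags at $w$ which do not belong to $e$. Therefore, for a flag $f$ at $v$, the total coefficient of $\Gamma^f$ is
$$
(|v|-2)+1-(|v|-1)=0.
$$

The remaining terms contract an edge of $\Gamma$ which has not been subdivided. The quantity $|v|-2$ is additive when two vertices merge, and the flags of the contracted graph are the flags of all other edges. So these terms add up to $-\Phi(\partial\Gamma)$. The sign comes from the extra edge at the front of the orientation.
\end{proof}

For cycles $y_1,\dots,y_n\in\sG$ we denote by $\Phi(y_1,\dots,y_n)\in\mathsf B_n$ the image of $\Phi(y_1)\otimes\dots\otimes\Phi(y_n)$ under \eqref{wedge}. It is a cycle supported on simple graphs.

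\section{Cycles over a fixed curve}

\subsection{The complex $\sF(C)$}
For a rooted graph $\Gamma$ of positive loop order put
$$
C_\Gamma=C[S_\Gamma]\times\prod_{v\text{ ordinary}}\Mb_{0,|v|},\qquad
\sF(C)=\bigoplus_\Gamma\big(\det E(\Gamma)\otimes H_\bullet(C_\Gamma)\big)_{\Aut\Gamma}.
$$
If $e$ is not a loop, gluing along $e$ gives a map $C_\Gamma\to C_{\Gamma/e}$. These maps define the differential of $\sF(C)$. The complex is graded by loop order, by the number of edges and by the degree of the decoration. As $C$ varies, each graded piece is a symplectic variation. Let $\mathsf Z\subset\sF(C)$ be the space of cycles supported on graphs without loops. It is a graded local subsystem.

Let $N_C(S)=H_\bullet(C^S)$. Pushing forward along $C_\Gamma\to C^{S_\Gamma}$ gives a chain map $p\colon\sF(C)\to\sG(N_C)$. Composing with \eqref{Pi} and passing to homology, we get a morphism of local systems
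$$
\pi_n\colon\mathsf Z\longrightarrow H_\bullet(C^n)\otimes\sH_\bullet^{\otimes n}.
$$
The target contains $(V\otimes\sH_\bullet)^{\otimes n}$. Inside it we consider the graded symmetric tensors $\Sym^n(V\otimes\sH_\bullet)$, where $V$ is treated as even and $\sH_\bullet$ is graded by the number of edges.

Choose $h$ disjoint simple closed curves on $C$ with independent homology classes. Their classes span a Lagrangian subspace $L\subset V$.

\begin{Prop}\label{key}
The image of $\pi_n$ contains $\Sym^n(L\otimes\sH_\bullet)$ for every $n\geq1$. The image of $\pi_2$ contains $\Sym^2(V\otimes\sH_\bullet)$.
\end{Prop}

The proof occupies the rest of this section. Let $a_1,\dots,a_n\in V$. For a marking $\mu\colon[n]\to S$, let $a_\mu\in H_n(C^S)$ be the product of $a_1,\dots,a_n$, placed in the factors $\mu(1),\dots,\mu(n)$, with point classes in the other factors. The diagonal $C\to C^T$ sends a class in $H_1(C)$ to the sum of its copies in the separate factors. Hence $\mu\mapsto a_\mu$ defines a chain map $\mathsf B_n\to\sG(N_C)$.

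Let $y_i\in\sG$ be homogeneous cycles of loop orders $m_i$, and let $\bar z\in\sG(N_C)$ be the image of $\Phi(y_1,\dots,y_n)$.

\begin{Lemma}\label{value}
The class of $\Pi_n(\bar z)$ is a nonzero multiple of the graded symmetrisation of $(a_1\otimes[y_1])\otimes\dots\otimes(a_n\otimes[y_n])$.
\end{Lemma}

\begin{proof}
Each application of $P$ lowers the valence of the root by at most one. So only the terms in which the root has valence $n$ contribute. These use a graph of the form $\Gamma_v$ in each of the $n$ factors. The $n$ cuts must then be made at the $n$ edges at the root, in some order $\tau$. Summing over the points of attachment gives the factor $\prod_i(2m_i-2)\neq0$, since $\sum_v(|v|-2)=2m-2$ in loop order $m$.

Reordering the $n$ bridges contributes the sign of $\tau$. So does permuting the odd classes $a_i$ in $H_n(C^n)$, and these two signs cancel. Up to a sign independent of $\tau$, what remains is the Koszul sign for permuting the $y_i$.
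\end{proof}

It is therefore enough to find $z\in\mathsf Z$ with $p(z)=\bar z$ in two cases: when each $a_i$ is the class of one of the chosen curves, and when $n=2$.

\subsection{Disjoint curves}
In the first case we take parallel copies where necessary, and represent the $a_i$ by pairwise disjoint, real analytic, simple closed curves $\gamma_i$.

For a marking $\mu\colon[n]\to S$, let the point $\mu(i)$ run along $\gamma_i$ for each $i$, and place the unmarked points at fixed distinct positions. No three points ever coincide, and $C[S]\to C^S$ is an isomorphism over the locus of such configurations. So this torus defines a class $t_\mu\in H_n(C[S])$ lifting $a_\mu$. For the same reason $t_\mu$ does not change when we move the unmarked points, keeping them distinct. Nor does it change under an isotopy of the $\gamma_i$ which keeps them disjoint.

\begin{Lemma}\label{tori}
Decorating the root by $t_\mu$ and the ordinary vertices by point classes defines a chain map $\mathsf B_n\to\sF(C)$.
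\end{Lemma}

\begin{proof}
Only contractions at the root need to be checked. Such a contraction attaches at the point $s\in S$ a fixed rational curve carrying the points of $T$. We may take this curve to be $\mathbb P^1$, attached at $\infty$, with marked points $c_t\in i\mathbb R$ for $t\in T$. We may also assume that the unmarked points of $S$ do not lie on the $\gamma_i$.

If $s$ is unmarked, we replace the rational curve by $|T|$ distinct points in a small disc around $s$. This is a homotopy to the torus for the same marking, as required.

Let $s=\mu(i)$. Choose a holomorphic coordinate $u\in\mathbb C/\mathbb Z$ on a thin annulus around $\gamma_i$, in which $\gamma_i=\mathbb R/\mathbb Z$. For small $\tau>0$, place the point $t\in T$ at $u+\tau c_t$, where $u$ runs along $\gamma_i$. This family extends continuously to $\tau=0$, where it is the family with the rational curve attached. For $\tau>0$ it is the diagonal circle in the torus $\prod_{t\in T}(\gamma_i+\tau c_t)$, which consists of configurations of distinct points. The diagonal circle is homologous to the sum of the coordinate circles. Multiplying by the remaining curves $\gamma_j$, we get $\sum t_{\mu'}$, where $\mu'$ runs over the markings obtained by moving the mark $i$ to a point of $T$. This is the differential of $\mathsf B_n$.
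\end{proof}

The image $z$ of $\Phi(y_1,\dots,y_n)$ under this map lies in $\mathsf Z$, and $p(z)=\bar z$. This proves the first part of Proposition \ref{key}.

\subsection{Two arbitrary classes}
For $n=2$ the curves may intersect, and a correction term is needed. Fix a point $x\in C$. The fibre of $C[S]\to C^S$ over $(x,\dots,x)$ is $\Mb_{0,S\sqcup\infty}$ when $|S|\geq2$.

\begin{Lemma}\label{kernel}
The map $H_2(C[S])\to H_2(C^S)$ is surjective. Its kernel $K(S)$ is zero for $|S|\leq2$. For $|S|\geq3$ the inclusion of the fibre induces an isomorphism $H_2(\Mb_{0,S\sqcup\infty})\cong K(S)$.
\end{Lemma}

\begin{proof}
By the blow-up formula, $H^2(C[S])$ is the direct sum of $H^2(C^S)$ and the space with basis the exceptional divisors $D_T$, $|T|\geq3$. The first summand restricts to zero on the fibre. The divisor $D_S$ restricts to $-\psi_\infty$. The other $D_T$ restrict to the boundary divisors with $T$ on one side. In M. Kapranov's description of $\Mb_{0,S\sqcup\infty}$ as an iterated blow-up of $\mathbb P^{|S|-2}$ \cite{Kap}, the class $\psi_\infty$ is the hyperplane class and these boundary divisors are the exceptional divisors. So the restrictions form a basis of $H^2(\Mb_{0,S\sqcup\infty})$. The lemma is the dual statement.
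\end{proof}

Let $\mathsf E\subset\sF(C)$ be the subcomplex in which the root is decorated by $K(S_\Gamma)$ and the ordinary vertices by point classes. Define $\eta\colon\mathsf E\to\sF(C)$ as follows. Turn the root into an ordinary vertex, decorated by the corresponding class in $H_2(\Mb_{0,S_\Gamma\sqcup\infty})$. Join its flag $\infty$ by a new edge $b$ to a new univalent root, decorated by the class of $x$. The orientation is $b\wedge o$.

Contracting $b$ gives back the original element. The other contractions commute with the identification of Lemma \ref{kernel}, since attaching a rational curve preserves the fibres over $x$. Hence $\partial\eta+\eta\partial$ is the inclusion of $\mathsf E$. Note also that $p\eta=0$ and that $\eta$ creates no loops.

Lift $\bar z$ to a chain $z'\in\sF(C)$ supported on simple graphs, with point classes at the ordinary vertices. Since $\bar z$ is a cycle, $\partial z'$ lies in $\mathsf E$. It contains no loops, because contracting an edge of a simple graph creates none. Therefore
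$$
z=z'-\eta\,\partial z'
$$
is a cycle without loops, and $p(z)=\bar z$. This completes the proof of Proposition \ref{key}.\qed

\section{Proofs of the main results}

\subsection{Genus at least two}
For every $h\geq1$ the varieties $C_\Gamma$ form a smooth projective family over $B$, whose total space maps to $\Mb_\Gamma$. Composing the edge map of Lemma \ref{edge} with the pushforward gives maps
$$
\cH(H_q(C_\Gamma))\longrightarrow H_{d+q}(\Mb_\Gamma)_\sM .
$$
They commute with isomorphisms of graphs and with gluing along edges which are not loops. So they define a chain map $\cH(\sF(C))\to\mathsf R$. By Lemma \ref{prim}(ii) it sends $\cH(\mathsf Z)$ to cycles of the whole Getzler--Kapranov complex. We obtain a morphism of Hodge structures
\begin{equation}\label{theta}
\theta\colon\cH(\mathsf Z)\longrightarrow\bigoplus_gH(\GK_g)_\sM .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thC}]
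Let $h\geq2$ and $N(S)=H_\bullet(\C^S)_\sM$. By Lemma \ref{prim}(iii) we have $H_\bullet(\Mb_{h,S})_\sM=H_\bullet(\C[S])_\sM$. Pushing forward to $\C^S$ therefore defines a chain map $\mathsf R\to\sG(N)$. The composition
$$
(\GK_g)_\sM\longrightarrow\mathsf R\longrightarrow\sG(N)\overset{\Pi_n}{\longrightarrow}N([n])\otimes\sG^{\otimes n}
$$
induces a map $\rho$ on homology. By the naturality of $\varepsilon$ and of $\Pi_n$ we have
$$
\rho\circ\theta=(\varepsilon\otimes1)\circ\cH(\pi_n).
$$
The functor $\cH$ is exact and $\varepsilon$ is injective. So $\cH(\operatorname{im}\pi_n)$ is a subquotient of $\bigoplus_gH(\GK_g)_\sM$, and by semisimplicity a direct summand.

By the Cauchy formula,
$$
\Sym^n(L\otimes\sH_\bullet)=\bigoplus_{|\lambda|=n}S_\lambda L\otimes S_\lambda\sH_\bullet .
$$
Suppose that $\lambda$ has at most $h$ rows. Since $L$ is Lagrangian, $S_\lambda L$ is then a nonzero subspace of the irreducible local system $V_\lambda\subset S_\lambda V$. The image of $\pi_n$ is a local subsystem, so by Proposition \ref{key} it contains $V_\lambda\otimes S_\lambda\sH_\bullet$. By the second part of the same proposition, the image of $\pi_2$ contains $\Lambda^2V\otimes\Lambda^2\sH_\bullet$, and hence $\Q(1)\otimes\Lambda^2\sH_\bullet$.

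It remains to count degrees. Suppose that the $n$ graph classes have total loop order $m$ and total degree $j$. The corresponding cycles of $\GK_{h+m}$ have $2m+j+n$ edges and decorations of degree $d+n$. Dualising and applying Proposition \ref{wss} gives both embeddings.
\end{proof}

\subsection{Genus one}
Let $h=1$. Then $\sM$ is not of Tate type, so $d=1$, and $\sM$ occurs in $H^1(\M_{1,1},\mathbb V_n)$ for some $n\geq2$. The map \eqref{theta} is still available. But $\rho$ is not, because of the quotient by translations, so we detect the cycles differently. Let $\sH_{\geq4}\subset\sH$ be the part of loop order at least four. For $n=10$ the following is contained in \cite{PW11}.

\begin{Prop}\label{genusone}
For all $j$ and $m$ there is an embedding
$$
H^1(\M_{1,1},\mathbb V_n)_\sM\otimes(\Sym^{n-1}\sH_{\geq4})^j_m\hookrightarrow\gr^WH_c^{2m+j+2n+7}(\M_{m+4}).
$$
\end{Prop}

\begin{proof}
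Let $|S|=n+1$. The variation $H_n(C^S/C)=\bigwedge^n(V\otimes\Q^S/\Q)$ has the direct summand $\Sym^nV\otimes\det S$. Only $H_1(B,-)$ contributes to the $\sM$-part of the Leray spectral sequence. Using Lemma \ref{prim}(iii), we get a map
$$
\nu\colon H_{n+1}(\Mb_{1,S})_\sM\longrightarrow\cH(H_n(C^S/C))\longrightarrow\cH(\Sym^nV)\otimes\det S,
$$
equivariant for permutations of $S$. It vanishes on classes pushed forward from a divisor of curves with a rational tail. Indeed, such a divisor maps to a diagonal of $C^S/C$, which is fixed pointwise by a transposition.

Let $\mathsf O$ be defined like $\sG$, but using graphs with at least one leg. Legs are unlabelled, count towards the valence, are never contracted, and do not enter the orientation. Define
$$
q\colon\mathsf R\longrightarrow\cH(\Sym^nV)\otimes\Sym\mathsf O
$$
as follows. It is zero unless the root has valence $n+1$, carries no loop and is decorated by a class of degree $n+1$, and the ordinary vertices have point classes. In that case apply $\nu$, cancel $\det S$ against the edges at the root in the orientation, and delete the root, so that these edges become legs. Contracting an edge at the root gives a class killed by $\nu$. Hence $q$ commutes with the differentials up to a constant sign. The same rule defines a map $q_C\colon\sF(C)\to\Sym^nV\otimes\Sym\mathsf O$, and the composition of $\cH(\sF(C))\to\mathsf R$ with $q$ is $\cH(q_C)$.

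Let $y_1$ be the tetrahedron. It is a cycle, since every contraction creates a multiple edge. Its automorphisms preserve the orientation and act transitively on its twelve flags. Let $K\in\mathsf O$ be the tetrahedron with one edge cut into two legs. The automorphisms of $K$ come from those of $y_1$, so $K\neq0$. It is a cycle for the same reason as $y_1$, and it is not a boundary because it is trivalent.

Let $y_2,\dots,y_n$ be homogeneous cycles of loop orders $m_i\geq4$. Take parallel copies of one curve $\gamma$ in Lemma \ref{tori}, and let $z\in\mathsf Z$ be the image of $\Phi(y_1,\dots,y_n)$. The terms of $z$ whose root has valence $n+1$ use a graph $\Gamma_f$ in exactly one factor, and $t_\mu$ projects to $\pm[\gamma]^n$ on each of them.

Project $\Sym\mathsf O$ to the direct summand with one factor of loop order two having two legs, and $n-1$ factors having one leg. Only the terms in which an edge of $y_1$ is subdivided survive. In the other factors forget the leg, with result zero if this leaves a bivalent vertex. This is a chain map to $\sG$, by the cancellation used in Lemma \ref{cut}. The image of $q_C(z)$ in homology is
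$$
\pm12\prod_{i\geq2}(2m_i-2)\cdot[\gamma]^n\otimes[K]\otimes[y_2]\cdots[y_n].
$$
The vector $[\gamma]^n$ generates the local system $\Sym^nV$. As in the proof of Theorem \ref{thC}, it follows that $\cH(\Sym^nV)\otimes\Sym^{n-1}(\sH_\bullet)_{\geq4}$ is a direct summand of $\bigoplus_gH(\GK_g)_\sM$. If $y_2,\dots,y_n$ have total loop order $m$ and total degree $j$, our cycles have genus $m+4$, have $2m+j+n+6$ edges, and have decorations of degree $n+1$. Now apply Proposition \ref{wss}.
\end{proof}

\subsection{Consequences}\label{last}

\begin{proof}[Proof of Theorem \ref{thB}]
Apply Theorem \ref{thC} if $h\geq2$ and Proposition \ref{genusone} if $h=1$. In every case we obtain a twist $\sM'$, a nonempty partition $\kappa$ and constants $g_0,i_0$ such that
$$
\sM'\otimes(S_\kappa\sH_{\geq4})^j_m\subset\gr^WH_c^{2m+j+i_0}(\M_{m+g_0})
$$
for all $j$ and $m$. Let $r=|\kappa|$. By \eqref{growth} we can fix distinct integers $m_1,\dots,m_{r-1}\geq4$ with $\sH^0_{m_i}\neq0$. Let $m_r\geq4$ be larger than all of them. The part of $S_\kappa\sH_{\geq4}$ which is linear in each of $\sH^0_{m_1},\dots,\sH^0_{m_r}$ is a nonempty sum of copies of their tensor product. So for $g=g_0+\sum_im_i$ and $k=i_0-2g_0$, the multiplicity in question is at least $\dim\sH^0_{m_r}$. Since $g-m_r$ is constant, \eqref{growth} gives the result.
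\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
We claim that a simple Hodge structure occurring in $H^\bullet(\Mb_{h,n})$ occurs in a tensor product of at most $h$ primitive ones. For $h=0$ the cohomology is of Tate type, and we take the empty product. For $h\geq1$, either the Hodge structure is primitive of genus $h$, or it occurs in the cohomology of a product \eqref{prod}. In the second case the claim follows from the K\"unneth formula and induction on $h$.

By Theorem \ref{thB} and Poincar\'e duality, each of these primitive factors occurs in $H^\bullet(\M_g)$ for all large $g$. Filling the remaining tensor factors with $H^0(\M_g)$ gives the first assertion.

Both Tannakian categories contain $\Q(-1)$, which is spanned by the class $\kappa_1\in H^2(\M_3)$ and equals $H^2(\Mb_{0,4})$. The first assertion now gives one inclusion, and Proposition \ref{wss} gives the other.
\end{proof}

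\begin{proof}[Proof of Theorem \ref{thD}]
Let $\sM$ be a simple summand. The cohomology of $\mathbb V_{a,b}$ vanishes when $a+b$ is odd, so $\sM$ has odd weight. If it occurs in some $H^\bullet(\Mb_{1,n})$, it is primitive of genus one, and Theorem \ref{thB} applies. Suppose that it does not.

By the Eichler--Shimura isomorphism, a simple Hodge structure occurring in $H^\bullet(\Mb_{1,n})$ or in $H_c^\bullet(\M_{1,1},\mathbb V_n)$ is either of Tate type, or has odd weight and occurs in some $H^\bullet(\Mb_{1,n'})$. In a tensor product of two of these which has odd weight, one factor is of Tate type. Hence $\sM$ does not occur in the cohomology of any product \eqref{prod} with $h=2$. For the same reason it does not occur in the compactly supported cohomology of $\mathbb V_{a,b}$ on $\mathcal A_2\setminus\M_2=\Sym^2\M_{1,1}$.

It follows that $\sM$ is a summand of $\gr^WH^3_c(\M_2,\mathbb V_{a,b})$. Up to a shift, every $\mathbb V_\lambda$ is a direct summand of the derived pushforward of the constant sheaf on $\M^{rt}_{2,|\lambda|}$. The proof of Lemma \ref{prim}(iii) uses only the condition on the products \eqref{prod}. It shows that $\sM$ occurs in $H^\bullet(\Mb_{2,a+b})$, so that $\sM$ is primitive of genus two. It also shows that
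$$
H_c^p(\M_2,\mathbb V_\lambda)_\sM\cong H^p(\M_2,\mathbb V_\lambda)_\sM
$$
for all $p$ and $\lambda$. Theorem \ref{thB} now gives the first assertion.

The coarse space of $\M_2$ is affine of dimension three, so the left hand side vanishes for $p<3$. Hence $d=3$. Also $(a,b)\neq(0,0)$, because $H^3(\M_2)=0$. The Schur functor $S_{(a,b)}$ of the span of $\sigma_3$ and $\sigma_5$ has a nonzero vector of degree $a$ in $\sigma_3$ and degree $b$ in $\sigma_5$. Theorem \ref{thC} with $j=0$ and $m=3a+5b$ gives the second assertion.
\end{proof}

\begin{remark}
In the proof of Theorem \ref{thB}, the last graph class may have any degree. M. Borinsky \cite{Bor} proved that the total dimension of $\sH_m$ is at least $(cm)^m$ for a constant $c>0$ and all large even $m$. Hence every primitive Hodge structure has total multiplicity at least $g^{g-o(g)}$ in $\gr^WH_c^\bullet(\M_g)$, after one fixed Tate twist, for all large $g$ of a suitable parity.
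\end{remark}

\end{document}
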